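# Finite-time blow-up for the three-dimensional Oldroyd-B system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite-energy solutions of the unforced incompressible Oldroyd-B system on $\mathbb R^3$ whose stress and velocity gradient blow up in finite time. The solvent viscosity is positive, and the initial conformation tensor is uniformly positive definite. The data lie in a Hölder class in which the system is locally well posed. The result holds for every relaxation time, finite or infinite, with or without inertia.

## 1. Introduction

The Oldroyd-B system for a velocity $u$ and a conformation tensor $\mathsf C$ is
$$
\begin{aligned}
&\rho(\partial_tu+u\cdot\nabla u)-\nu_s\Delta u+\nabla P=G\operatorname{div}\mathsf C,\qquad \operatorname{div}u=0,\\
&\partial_t\mathsf C+u\cdot\nabla \mathsf C=\nabla u\,\mathsf C+\mathsf C\,\nabla u^{T}-\lambda^{-1}(\mathsf C-I).
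\end{aligned}\tag{1.1}
$$
Here $\rho\ge0$, $\nu_s,G>0$ and $\lambda\in(0,\infty]$. The case $\rho=0$ is creeping flow. The case $\lambda=\infty$, $\mathsf C=FF^T$ is Hookean viscoelasticity.

**Previous results.** Global solutions near equilibrium were obtained by Chemin–Masmoudi [2]. For $\lambda=\infty$ they were obtained by Lin–Liu–Zhang [12] and Lei–Liu–Zhou [11], under div–curl conditions on $F$. Zhu [18] removed those conditions, and Pan–Xu–Zhu [14] did so for compressible flows in critical spaces.

Constantin–Sun [5], Constantin, and Constantin–La [4] proved local existence and uniqueness for stresses in $C^\alpha\cap L^p$. Small data in such a class give global creeping flows [5].

For large data there are continuation criteria [2, 10, 15, 17], but global regularity has remained open; see [15, 17]. The singularities in [8, 16] concern compressible models without solvent viscosity. The Navier–Stokes singularity in [13] uses inertia and an external force. To my knowledge, no finite-energy singularity of (1.1) was known in any well-posedness class.

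**Theorem.** *There is $\alpha\in(0,1)$ such that, for all $\rho,\nu_s,G,\lambda$ as above and all sufficiently small $T>0$, system (1.1) has a solution on $[0,T)\times\mathbb R^3$ with the following properties.*

1. *$\mathsf C_0\ge I$, and $\mathsf C_0-I\in C^\alpha\cap H^1$ is compactly supported and smooth outside the origin. If $\rho>0$, then $u_0\in C^{1,\alpha}\cap H^1$.*
2. *On each $[0,T']$ with $T'<T$, the fields $\nabla u$ and $\mathsf C-I$ are bounded in $C^\alpha\cap L^2$, $u$ is bounded in $L^6$, and $\rho u$ is bounded in $L^2$. The solution is unique in this class, and $\mathsf C$ is uniformly positive definite on $[0,T']$.*
3. *For some $c>0$ and all $t$ near $T$,*
$$
|\nabla u(t,0)|\ge\frac1{3(T-t)},\qquad \sup_{t'\le t}\|\mathsf C(t')\|_\infty\ge\frac{c}{(T-t)|\log(T-t)|}.
$$
*Moreover $\|\nabla u(t)\|_\infty+\|\mathsf C(t)\|_\infty=O((T-t)^{-1})$. If $\rho>0$, then $u$ stays bounded.*

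Thus the local Hölder theory cannot be made global, and the cause is purely elastic. Taking $\lambda=\infty$ and $F_0=\mathsf C_0^{1/2}$ gives blow-up for incompressible Hookean viscoelasticity without the div–curl conditions.

The exponent $\alpha$ is small. The theorem does not treat smooth data, data satisfying the div–curl conditions, two dimensions, or compressible flow.

**Mechanism.** Near the origin the flow is a biaxial extension at rate $a/(T-t)$, with $a$ slightly above $1/2$. It is driven by nested shells of rank-one stress, each stretched by the shells outside it.

Positive definiteness obstructs this picture. Shells placed in Hölder data have amplitudes tending to zero, while the background stress is stretched by the same factor and dominates them. Two devices overcome this.

* The compressed axis cycles through the three coordinate directions. This keeps the background stress below the strain rate.
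* The flow manufactures the shells from the background. A tiny, rapid modulation of the tension in a loaded direction $\mathbf f$ produces a shear when its wave vector becomes oblique. The shear tilts part of the load into an unloaded direction $\mathbf e$, which is then stretched. After averaging, this is a rank-one stress with a prescribed profile.

Reducing a nonlocal strain to a sum over scales follows Kiselev–Šverák [9] and Elgindi [7]. Successive layers, and the addition of localized waves to exact solutions, are used for the Euler equations in [6, 13, 1]. Producing a rank-one tensor by oscillation goes back to Nash. We compare solutions in Lagrangian variables, as in [4].

## 2. The strain schedule

Rescale so that $T=1$, and put $g=GT/\nu_s$, $\beta=T/\lambda$, $\tau=g\mathsf C$. Then
$$
\begin{aligned}
&\varrho(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla P=\operatorname{div}\tau,\qquad \operatorname{div}u=0,\\
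&(\partial_t+u\cdot\nabla)\tau=\nabla u\,\tau+\tau\nabla u^T-\beta(\tau-gI),
\end{aligned}\tag{2.1}
$$
with $\varrho\in\{0,1\}$. All solutions will be *symmetric*, meaning equivariant under the three coordinate reflections. Then $u(t,0)=0$, and $\nabla u$ and $\tau$ are diagonal on the coordinate axes.

**Parameters.** Let $\mu\ge1000$ be a large absolute constant, and set
$$
\sigma=\frac1{10\mu^2},\quad a=\frac12+9\sigma,\quad p=1+16\sigma,\quad L_n=\mu^n,\quad H_n=\exp L_n .
$$
The other parameters are chosen in this order:

1. $\delta\ll\mu^{-4}$;
2. $B$, $\delta_1$, the profiles $\varphi$, and $\Lambda$, all in Section 3;
3. a large $C_0$, then a small $\kappa$, then a large $C_2$;
4. a large starting index $m$.

We assume $g,\beta\le H_m^{-3}$, which holds for small $T$.

The letter $C$ denotes absolute constants. In Sections 2–4, constants in $\lesssim$ may depend on $\mu$ and on items 1–2 only. We write $o(1)$ for quantities made arbitrarily small by taking $\kappa$ small and then $m$ large, uniformly in $n\ge m$.

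For a *level* $H>0$ put
$$
s=1-t,\qquad z=1+Hs,\qquad h=h_H=(1+H)/z .
$$
Then $1\le h\le1/s$ and $\dot h=hH/z\le h^2$. We write $z',h'$ for the values at an earlier time $t'$, so that $h/h'=z'/z$. For a diagonal matrix $D$ and a coordinate vector $\mathbf e$, $D_{\mathbf e}$ is the corresponding entry.

**The schedule.** Index the coordinate vectors $e_n$ modulo 3, and let $\Pi_n=I-3e_n\otimes e_n$. Phase $m$ is the interval $(-\infty,L_{m+1}]$. Phase $n>m$ is $[L_n,L_{n+1}]$.

Set $M(L)=a\Pi_n$ in phase $n$, except on the transition intervals $[L_n,L_n+\Lambda]$, $n>m$. On these, $M$ moves at constant speed along the polygon
$$
a\Pi_{n-1},\quad \tfrac34\Pi_{n-1},\quad \tfrac34\Pi_n,\quad a\Pi_n .
$$
The *fibre direction* of phase $n$ is $\mathbf e=e_{n+1}$. Throughout phase $n$, $M_{\mathbf e}$ is a largest entry of $M$. Also
$$
M_{\mathbf e}\ge a\ \text{ on }[L_{n-1}+\Lambda,L_{n+1}],\quad\text{and on }(-\infty,L_{n+1}]\text{ if }n\le m+1.\tag{2.2}
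$$
The target strain and its time integral are
$$
A^*(H,t)=\int_0^H\frac{M(\log y)}{(1+ys)^2}\,dy,\qquad
\ell^*(H,t)=\int_t^1A^*=\int_0^H\frac{sM(\log y)}{1+ys}\,dy .
$$

Call a continuous, diagonal, trace-free path $A(t)$ *admissible at level $H$* if $|A-A^*(H,\cdot)|\le\delta H/z+1$. Its propagator $F(t,t')=\exp\int_{t'}^tA$ satisfies
$$
\Big|\log F(t,t')-\int_{\log h'}^{\log h}M\,dL\Big|\le\delta\log\frac h{h'}+C,
\qquad |F(t,t')|\lesssim\Big(\frac h{h'}\Big)^{a+2\delta}.\tag{2.3}
$$
Indeed, as a function of $\log y$, the kernel $\frac y{1+y}-\frac{ys}{1+ys}$ is within a bounded $L^1$ distance of the indicator of $[0,\log(1/s)]$. This gives the first bound. The second follows because an interval of length $l$ meets at most $2+l/L_m$ transitions.

Put
$$
S_{\rm in}=gI+\sum_{i=m}^{m+2}H_{i-2}^{-3}\,e_i\otimes e_i .
$$
The *background* of a matrix path $A$ is the solution of
$$
\dot S=AS+SA^T-\beta(S-gI),\qquad S(0)=S_{\rm in}.
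$$

**Lemma 2.1.** *If $A$ is admissible at level $H$, then $|S|\lesssim H_{m-2}^{-1}h^{1-\sigma}$.*

*Proof.* The case $H\le1$ is immediate. Otherwise put $L=\log h$, so that $dt\le2\exp(-L)\,dL$. For $i\in\{m,m+1,m+2\}$ let $I_i$ be the union of the phases $n\equiv i \pmod 3$. By (2.3),
$$
F(t,t')_{e_i}^2\lesssim\exp\big((2a+4\delta)(L-L')-3|I_i\cap[L',L]|\big).
$$
Duhamel's formula gives
$$
S_{e_i}\lesssim H_{i-2}^{-3}(1+L)\exp\big((2a+4\delta)L-2|I_i\cap[0,L]|\big).
$$
We have $|I_i\cap[0,L]|\ge(1-\mu^{-1})\mu^{-2}L-L_{i-2}$, as one checks at the left endpoints of the components of $I_i$. So the last exponent is at most $(1+18\sigma+4\delta-19.9\sigma)L+2L_{i-2}$. ∎

We use the classical dumbbell representation $S=\mathbb E\,\xi\otimes\xi$, where
$$
d\xi=(A-\beta/2)\xi\,dt+\sqrt{\beta g}\,d\mathsf B,\qquad \mathbb E\,\xi(0)\otimes\xi(0)=S_{\rm in}.\tag{2.4}
$$
Here $\mathsf B$ is a Brownian motion independent of $\xi(0)$. We use the same $\mathsf B$ and $\xi(0)$ for every $A$, so differences of these processes solve ordinary differential equations.

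## 3. The Stokes operator

Write $\mathcal T\Sigma=\nabla U$, where $-\Delta U+\nabla P=\operatorname{div}\Sigma$ and $\operatorname{div}U=0$. This is a Calderón–Zygmund operator. Away from zero its kernel $\mathcal G$ is smooth, even and homogeneous of degree $-3$. Put
$$
[f]_r=r^\delta[f]_{C^\delta(\{r/2\le|x|\le2r\})}.
$$

**Lemma 3.1.** *Suppose $\omega(r)\le C\omega(r')\max(r/r',r'/r)^{\delta/2}$ and $\int_0^\infty\omega\,dr/r<\infty$. Let $\Sigma\in L^2\cap C^\delta$ satisfy $[\Sigma]_r\le\omega(r)$. Then*
$$
[\mathcal T\Sigma]_r\lesssim\omega(r),\qquad|\mathcal T\Sigma(x)|\lesssim\int_{|x|}^\infty\omega\,\frac{dr}r .
$$
*If also $|\Sigma(x)|\le\omega(|x|)$, then $\big|\mathcal T\Sigma(x)-\int_{|y|>|x|}\mathcal G\Sigma\,dy\big|\lesssim\omega(|x|)$.*

*Proof.* Let $\psi_j=\psi(2^{-j}\cdot)$, where $\psi=1$ on $B_1$ and $\psi\in C_c^\infty(B_2)$. Let $c_j=\Sigma(2^je_1)$. Then $\Sigma$ is the sum of the pieces
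$$
\Sigma_j=(\Sigma-c_j)\psi_j-(\Sigma-c_{j-1})\psi_{j-1}.
$$
After rescaling by $2^j$, the piece $\Sigma_j$ is supported in $B_2$ and has $C^\delta$ norm $\lesssim\omega(2^j)$. The Schauder estimate and the decay of $\mathcal G$ give
$$
[\mathcal T\Sigma_j]_r\lesssim\omega(2^j)\min(r/2^j,2^j/r)^\delta,\qquad
|\mathcal T\Sigma_j(x)|\lesssim\omega(2^j)\min(1,2^j/|x|)^3 .
$$
Sum over $j$. For the last assertion use the pieces $(\psi_j-\psi_{j-1})\Sigma$. When $2^j>|x|$, compare the values of their transforms at $x$ and at $0$. ∎

For a profile $\varphi$ and a diagonal matrix $\ell$, define
$$
\mathcal A_\varphi(\ell)=\exp(-2\ell_{\mathbf e})\;\mathcal T\big[\varphi^2(\exp(\ell)\,\cdot)\,\mathbf e\otimes\mathbf e\big](0).
$$
This is the strain at the origin from a shell that will become $\varphi^2\,\mathbf e\otimes\mathbf e$ after the deformation $\exp\ell$.

**Lemma 3.2.** *Given $\delta_1>0$, there are profiles $\varphi_M$ and a number $\Lambda$ as follows. The profiles are even in each variable, bounded in $C^\infty$, and supported in a fixed compact subset of $\{1<|x|<2,\ x_1x_2x_3\ne0\}$.*

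*Let $\log H$ lie in phase $n$, and put $M=M(\log H)$, $\mathbf e=e_{n+1}$. If $|\ell-\ell^*(H,t)|\le\delta\log z+1$ and $\ell_{\mathbf e}\ge(a-\delta)\log z-2$, then*
$$
|\mathcal A_{\varphi_M}(\ell)-Mz^{-2}|\le Cz^{-3/2}|\ell-\ell^*|+\delta_1z^{-p}.
$$

*Proof.* Take $\mathbf e=e_1$, and set
$$
c=-\frac{2-2M_{\mathbf e}}{\operatorname{tr}M^2}\,M,\qquad\Theta(x)=\prod_i|x_i|^{c_{i}},
$$
where $c_i$ are the diagonal entries of $c$. Then $\sum c_i=0$, and $c_i\ge-4/9$ along the whole polygon.

The Stokes velocity of a point stress $e_1\otimes e_1$ is $x\psi(x)$, where $\psi=\partial_1\big(x_1/(8\pi|x|^3)\big)$. A derivative of a function homogeneous of degree $-2$ has zero spherical mean. Apply this to $x_i\psi\Theta$, and then to $x_1|x|^{-3}\Theta$:
$$
\int_{S^2}\partial_i(x_i\psi)\,\Theta=-c_i\int_{S^2}\psi\Theta=\frac{c_1c_i}{8\pi}\int_{S^2}\Theta .
$$
The matrix $c_1c$ is a positive multiple of $M$. So a suitable positive multiple $\varphi_\circ^2$ of $\Theta\mathbf 1_{\{1<|x|<2\}}$ satisfies, exactly,
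$$
\mathcal A_{\varphi_\circ}(\ell)=M\exp\big(-2\ell_{\mathbf e}+\operatorname{tr}(c\ell)\big).
$$
At $\ell=M\log z$ this equals $Mz^{-2}$.

Suppose $|\ell-M\log z|\le\delta\log z+2$. Then
$$
|\mathcal A_{\varphi_\circ}(\ell)-Mz^{-2}|\le Cz^{-3/2}|\ell-M\log z|.
$$
Also $|\mathcal A_\varphi(\ell)|\le Cz^{-3/2}$ whenever $0\le\varphi\le\varphi_\circ$. By dominated convergence, we can therefore multiply $\varphi_\circ$ by a fixed smooth cutoff and change $\mathcal A$ by at most $\frac12\delta_1z^{-p}$, uniformly in this range. This defines $\varphi_M$.

For every $\ell$ we have $|\mathcal A_{\varphi}(\ell)|\le C\|\varphi\|_\infty^2\exp(-2\ell_{\mathbf e})$. Since $2a-2\delta>p$, the lemma follows when $z$ exceeds some $Z$ independent of $\Lambda$.

For $z\le Z$, the bound $|dM/dL|\le C/\Lambda$ gives $|\ell^*-M\log z|\le CZ/\Lambda$. Take $\Lambda$ large. ∎

Define the *tolerance*
$$
\mathfrak t(H,t)=\delta\frac Hz\Psi(z),\qquad\Psi(z)=\exp(-Bz^{-\sigma}).
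$$
It satisfies
$$
\int_t^1\mathfrak t\le\delta\Psi\log z,\qquad
\partial_H\mathfrak t=\delta\Psi\big[z^{-2}+B\sigma(1-z^{-1})z^{-1-\sigma}\big].
$$
With $C$ from Lemma 3.2, fix $B$ large and then $\delta_1$ small, so that for all $z\ge1$
$$
C\delta z^{-3/2}\Psi\log z+2\delta_1z^{-p}\le\tfrac14\partial_H\mathfrak t .\tag{3.1}
$$

## 4. One generation of shells

Fix $n\ge m$ and $\mathbf e=e_{n+1}$. Put $H^+=H_{n+1}$. Put $H^-=H_n$ if $n>m$, and $H^-=1/H_m$ if $n=m$.

Let $A_0(t)$ be continuous, diagonal and trace-free, with
$$
|A_0-A^*(H^-,\cdot)|\le\tfrac12\mathfrak t(H^-,\cdot)+\eta,\qquad\eta=o(1).\tag{4.1}
$$
Denote its propagator, background and process (2.4) by $F_0$, $S_0$ and $\xi^0$.

We consider a two-scale system for $U(t,x)$, $\nu(t,x)$ and $\tau(t,x,\theta)$. Here $\theta\in\mathbb R/2\pi\mathbb Z$, $\langle\cdot\rangle$ is the mean in $\theta$, and $v=A_0x+U$:
$$
\begin{aligned}
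&(\partial_t+v\cdot\nabla)\tau=(\nabla v+b\otimes\nu)\tau+\tau(\nabla v+b\otimes\nu)^T-\beta(\tau-gI),\\
&(\partial_t+v\cdot\nabla)\nu=-\nabla v^T\nu+(\nu\cdot\nabla v\,\nu)\nu,\\
&b=-(I-\nu\otimes\nu)(\tau-\langle\tau\rangle)\nu,
\end{aligned}\tag{4.2}
$$
$$
\nabla U=\mathcal T(\langle\tau\rangle-S_0).\tag{4.3}
$$
The second equation preserves $|\nu|\le1$. It is the equation satisfied by the unit normal of a transported phase.

**Proposition 4.1.** *System (4.2)–(4.3) has a symmetric solution on $[0,1]$ with the following properties.*

* **(a)** $|A_0+\nabla U(\cdot,0)-A^*(H^+,\cdot)|\le\frac12\mathfrak t(H^+,\cdot)+\eta$.
* **(b)** $|\nabla U|+|\tau-S_0|\lesssim C_0\int_{H^-}^{H^+}z^{-1-\sigma}dH$.
* **(c)** $\|(1+|x|^2)^{5/8}(\nabla U,\tau-S_0,\nu)\|_{H^8_{x,\theta}}\le(H^+)^{C/\kappa}$.
* **(d)** *The data $\tau(0)-S_{\rm in}$ and $\nu(0)$ are smooth, with compact support in $\{|x|\le (H^+)^C,\ x_1x_2x_3\neq0\}$.*

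*If $n\le m+1$, then $\tau(0)\ge S_{\rm in}$, $\tau$ is independent of $\theta$, and $\nu=0$. If $n\ge m+2$, then*
$$
\tau(0)=S_{\rm in}+\varepsilon(x)\cos\theta\;H_{n-3}^{-3}\,e_{n-1}\otimes e_{n-1},\qquad|\varepsilon|\le H_n^{-8\sigma}.
$$
*In that case $\nu(0)=\nabla\phi_0$ near $\operatorname{supp}\varepsilon$, where $\phi_0=\sum k_i|x_i|$ and $k$ is a unit vector.*

The proof occupies the rest of this section. If $n\le m+1$, put $t_d=0$ and $\chi=1$, and skip Section 4.1.

### 4.1. The linear tilting problem

Let $n\ge m+2$. Put $\mathbf f=e_{n-1}$ and $K=H_n^\sigma$, so that $H_{n-2}=K^{10}$. Define times $t_c<t_d$ and a nondecreasing function $\chi$ by
$$
s_c=H_{n-1}^{-1},\qquad s_d=K^{-1/3}s_c,\qquad\chi(t)=\min\{1,(K^{10}s_c/s)^{3/2}\}.
$$
Write $X\preceq Y$ if $X\le K^{C/\mu}Y$. All fixed constants are $\preceq1$. So are $H_{n-3}$, $s_d^{-\sigma}$, $(H^+)^\delta$, $\log H^+$ and $\exp(n\Lambda)$.

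On $[0,t_d]$, every $h_H$ with $H\ge H_n$ is comparable to $1/s$. There (2.3) gives
$$
|F_0(t,t')|\preceq(h/h')^{1/2},\qquad|F_0(t,t')^{-1}|\preceq h/h'.\tag{4.4}
$$

Let $k$ be the unit vector along $F_0(t_c,0)(\mathbf e+\mathbf f)$. Under $A_0$, the corresponding normal and a transported tangent direction are
$$
\nu^0=\frac{\mathbf f+\vartheta\mathbf e}{\sqrt{1+\vartheta^2}},\qquad
\mathbf m=\frac{\mathbf e-\vartheta\mathbf f}{\sqrt{1+\vartheta^2}},\qquad
\vartheta(t)=\frac{F_0(t_c,t)_{\mathbf e}}{F_0(t_c,t)_{\mathbf f}} .
$$
Let $\dot\zeta^0=(A_0-\beta/2)\zeta^0$, with $\zeta^0(0)=\zeta_{\rm in}=H_{n-3}^{-3/2}\mathbf f$. Then $\zeta^0\otimes\zeta^0\le S_0$.

The direction $\mathbf f$ is stretched in phases $n-3$ and $n-2$, and compressed in phase $n-1$. The direction $\mathbf e$ is compressed in phase $n-2$, and stretched in phase $n-1$. Earlier phases cost only a power of $H_{n-3}$. Hence (2.3) gives
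$$
\begin{gathered}
\vartheta\preceq\chi\ \text{ on }[0,t_d],\qquad\vartheta(t_d)\preceq K^{-1/2},\\
|\zeta^0(t_c)|\succeq s_c^{-1/2},\qquad|\zeta^0(t_d)|\preceq K^{-1/2}s_d^{-1/2}.
\end{gathered}\tag{4.5}
$$

Define a random vector $w^0$ by $w^0(0)=0$ and
$$
\begin{aligned}
\dot w^0&=(A_0-\beta/2)w^0+(\xi^0\cdot\nu^0)\,b^0,\\
b^0&=-\mathbb E[(\xi^0\cdot\nu^0)w^0]-(\zeta^0\cdot\nu^0)(I-\nu^0\otimes\nu^0)\zeta^0 .
\end{aligned}\tag{4.6}
$$

**Lemma 4.2.** *We have $w^0=\varpi\,\mathbf m$ with $\varpi$ scalar, and $(\mathbb E\varpi^2)^{1/2}\preceq\chi h^{1/2}$ on $[0,t_d]$. Moreover*
$$
W:=(\mathbb E\varpi(t_d)^2)^{1/2}\succeq s_d^{-1/2}.
$$

*Proof.* The source is parallel to the transported direction $\mathbf m$, so $w^0=\varpi\mathbf m$. Put
$$
\mathsf r=\nu^0\cdot S_0\nu^0,\qquad\mathsf s=\frac{|\zeta^0|^2\vartheta}{1+\vartheta^2},\qquad\mathsf y=\mathbb E[\varpi\,\xi^0\cdot\nu^0].
$$
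Then $b^0=(\mathsf s-\mathsf y)\mathbf m$, $\ 0\le\mathsf s\preceq\chi h$, and $\mathsf y^2\le\mathsf r\,\mathbb E\varpi^2$. Lemma 2.1 gives $\int\mathsf r\,dt=o(1)$. The upper bound follows from (2.3) and Gronwall's inequality.

Direct differentiation gives
$$
\begin{aligned}
\dot{\mathsf y}&=(\mathbf m\cdot A_0\mathbf m+\nu^0\cdot A_0\nu^0-\beta-\mathsf r)\mathsf y+\mathsf r\mathsf s,\\
\tfrac d{dt}\mathbb E\varpi^2&=(2\mathbf m\cdot A_0\mathbf m-\beta)\mathbb E\varpi^2+2\mathsf s\mathsf y-2\mathsf y^2 .
\end{aligned}
$$
Thus $\mathsf y\ge0$. For $s_c\le s\le2s_c$, $\vartheta$ is comparable to $1$, and $\mathsf r,\mathsf s\succeq s_c^{-1}$ by (4.5). Hence $\mathsf y(t_c)\succeq s_c^{-1}$, and so $\mathbb E\varpi(t_c)^2\ge \mathsf y^2/\mathsf r\succeq s_c^{-1}$.

After $t_c$, use $\mathsf s\mathsf y\ge0$, $\ \mathsf y^2\le\mathsf r\,\mathbb E\varpi^2$, and
$$
\exp\int_{t_c}^{t_d}\mathbf m\cdot A_0\mathbf m=\frac{|F_0(t_d,t_c)(\mathbf e-\mathbf f)|}{\sqrt2}\succeq(s_c/s_d)^{1/2}.\qquad∎
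$$

### 4.2. The fixed-point problem

Let $J=\lceil\kappa^{-1}\log(H^+/H^-)\rceil$ and $r_j=2^{-j}$. Define $H(r)=H^-$ for $r\ge1$ and $H(r)=H^+$ for $r\le r_J$, with $\log H$ affine in $\log r$ in between. For $1\le j\le J$ put
$$
d_j=H(r_j)-H(r_{j-1})\le\kappa H(r_j),\qquad\varphi_j=\varphi_{M(\log H(r_j))}.
$$
With $H=H(r)$, define
$$
\omega(r,t)=\kappa\,\chi(t)\,Hz^{-p}\min(1,1/r,r/r_J)^{\delta/2}.
$$
This weight satisfies the hypotheses of Lemma 3.1. Since $|\partial_H(Hz^{-p})|\le z^{-p}$,
$$
\int_r^\infty\omega\,\frac{dr}r\lesssim\chi\Big(\int_{H^-}^{H}z^{-p}dH+\kappa Hz^{-p}\Big).\tag{4.7}
$$

Let $\|f\|_{(1)}=\||x|^{1/2}\nabla_xf\|_{L^6}$, and let $\|f\|_{(2)}$ be the norm in (c). The weights $|x|^3$ and $(1+|x|)^{5/2}$ belong to the Muckenhoupt classes $A_6$ and $A_2$. So $\mathcal T$ is bounded in both norms.

For symmetric, divergence-free $U$, put $A_r(t)=\nabla v(t,re_1)$. This matrix is diagonal and trace-free. Let $\mathcal K$ be the set of such $U$ with $\nabla U\in C([0,1];L^2)$ and:

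* **(K1)** $[\nabla U(t)]_r\le C_0\,\omega(r,t)$ for all $r,t$.
* **(K2)** $|A_r-A^*(H(r),\cdot)|\le\mathfrak t(H(r),\cdot)+\eta$ for all $r$.
* **(K3)** $\|\nabla U(t)\|_{(i)}\le Q_i\,h_{H^+}^{C_1}$ for $i=1,2$.

Here $Q_1=(H^+)^{C_1}$, $Q_2=(H^+)^{C_1/\kappa}$, and $C_1$ is a large absolute constant. The set $\mathcal K$ is closed and convex.

It is also nonempty. Mollify $H(r)$ at unit scale in $\log r$ to obtain $\tilde H$, and take
$$
U=-\tfrac13\operatorname{curl}(x\times\tilde Ax),\qquad\tilde A=\chi(t)\big(A^*(\tilde H(|x|),t)-A^*(H^-,t)\big).
$$
Conditions (K1) and (K3) follow by differentiation. Condition (K2) follows from (3.1) and (4.1), because $z^{-2}=o(1)z^{-p}$ whenever $\chi<1$.

Given $U\in\mathcal K$, let $F_r$ be the propagator of $A_r$, and put $D_j(t)=F_{r_j}(1,t)$. The *ideal shells* are
$$
\Sigma_j^*(t,x)=d_j\,D_j(t)_{\mathbf e}^{-2}\,\varphi_j^2\big(D_j(t)x/r_j\big)\,\mathbf e\otimes\mathbf e .
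$$
We choose data depending on $U$.

* If $n\le m+1$, take $\tau(0)=S_{\rm in}+\sum_j\Sigma_j^*(0)$ and $\nu=0$.
* If $n\ge m+2$, take $\tau(0)=S_{\rm in}+\varepsilon\cos\theta\,\zeta_{\rm in}\otimes\zeta_{\rm in}$, where
$$
\varepsilon(x)=\sum_j\varepsilon_j\varphi_j\big(D_j(0)x/r_j\big),\qquad\varepsilon_j=\frac{\sqrt{2d_j}}{W\,D_j(t_d)_{\mathbf e}} .
$$
Take $\nu(0)=\nabla\phi_0\sum_j\tilde\varphi(D_j(0)x/r_j)$. Here $0\le\tilde\varphi\le1$ is a fixed cutoff of the same type as the profiles, equal to $1$ near their supports.

By (K1), $D_jD_{j+1}^{-1}=I+o(1)$. So different shells have disjoint supports.

By (2.2) and (2.3),
$$
F_r(t,t')_{\mathbf e}\gtrsim(z'/z)^{a-\delta}\qquad(t_d\le t'\le t).\tag{4.8}
$$
Together with Lemma 4.2, this gives
$$
\varepsilon_j\preceq H(r_j)^{-9\sigma}\le K^{-9}.\tag{4.9}
$$
So the data have the form stated in the proposition.

Solve (4.2) along the flow of $v$, and define $\nabla\widehat U=\mathcal T(\langle\tau\rangle-S_0)$. The linear representation (4.15) below shows that the solution exists on $[0,1]$. We will prove that $U\mapsto\widehat U$ is a compact self-map of $\mathcal K$.

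### 4.3. Particle paths and the background

Fix $t_0$ and $r$. Let $H=H(r)$ and $z_0=z(t_0)$. For $2\le R\lesssim z_0^C$, put
$$
\Omega=\{r/R\le|x|\le rR\},\qquad\|f\|=\sup_\Omega|f|+r^\delta[f]_{C^\delta(\Omega)} .
$$
This is a Banach algebra norm. We take a supremum over $\theta$ and, for random fields, the root mean square of the norm.

Let $X(t,x)$, $t\le t_0$, be the path of $v$ with $X(t_0,x)=x\in\Omega$. We regard equations along these paths as ordinary differential equations in this algebra.

By (K1) and (K2), $|\nabla v(t,x)|\le C\min(1/s,\,1+H(|x|))$. Hence $X(t,\cdot)$ distorts radii and distances by a factor $\lesssim(z/z_0)^C$. To see this, use the first bound while $s\ge1/(1+H)$. If any time remains, then $R\lesssim1$, and the second bound applies.

Chaining (K1) over dyadic annuli now gives
$$
E(t):=\nabla v(t,X)-A_r(t),\qquad\|E(t)\|\lesssim C_0\,\omega(r,t)\,(Rz/z_0)^{C\delta}.\tag{4.10}
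$$
We also have the elementary bound
$$
\int_0^t\omega(r,t')(z'/z)^{c}\,dt'\lesssim\frac{\omega(r,t)}h\le\kappa z^{-16\sigma}\qquad(0\le c\le15\sigma).\tag{4.11}
$$

By symmetry, $v_i(x)/x_i=\int_0^1\partial_iv_i(x^y)\,dy$, where $x^y$ is $x$ with $x_i$ replaced by $yx_i$. Since $y|x|\le|x^y|\le|x|$ and $y^{-C\delta}$ is integrable, the bound (4.10) also holds for $v_i(X)/X_i-(A_r)_{ii}$. Integrating in time,
$$
\big(F_r(t_0,0)X(0,x)\big)_i=x_i\exp\psi_i(x),\qquad\|\psi_i\|\lesssim C_0\kappa .\tag{4.12}
$$

Let $\bar\xi$ and $\xi^r$ be the processes (2.4) for $\nabla v(t,X)$ and for $A_r$. Their difference solves an equation with matrix $A_r+E-\beta/2$ and source $E\xi^r$.

Apply Lemma 2.1, (2.3) and (4.11). The exponent needed in (4.11) is $a-\frac{1-\sigma}2+C\delta<15\sigma$. We obtain
$$
\|\bar\xi-\xi^r\|\lesssim H_{m-2}^{-1/2}h^{(1-\sigma)/2}\,\frac{C_0\omega(r,t)}h\,(Rz/z_0)^{C\delta}.
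$$
The process $\xi^r$ does not depend on $x$. Consequently, taking $R=2$ and $t=t_0$ for the second bound,
$$
\|\bar\xi\|^2\le o(1)h^{1-\sigma},\qquad[\mathbb E\,\bar\xi\otimes\bar\xi\,]_r\le o(1)\,\omega(r,t_0).\tag{4.13}
$$

### 4.4. The shells

Write $\langle\tau\rangle=\mathbb E\,\bar\xi\otimes\bar\xi+\sum_j\Sigma_j$, where $\Sigma_j$ is carried by the particles of the $j$-th shell. Take $r=r_j$ and $H=H(r_j)$.

By (4.12) with $t_0=1$, these particles end at radius comparable to $r_j$. So at time $t_0$ they lie well inside $\Omega$, for a suitable $R\lesssim z_0^C$. Also by (4.12),
$$
\big\|\varphi_j(D_j(0)X(0,\cdot)/r_j)-\varphi_j(D_j(t_0)\,\cdot/r_j)\big\|\le o(1)z_0^{C\delta},
$$
and each of these two functions has norm $\lesssim z_0^{C\delta}$.

We claim that at time $t_0$
$$
\begin{aligned}
\|\Sigma_j-\mathbf 1_{\{t_0\ge t_d\}}\Sigma_j^*\|&\le o(1)\,\kappa\chi Hz_0^{-1-17\sigma},\\
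\|\Sigma_j^*\|&\lesssim\kappa Hz_0^{-1-17\sigma}\qquad(t_0\ge t_d).
\end{aligned}\tag{4.14}
$$
The second bound follows from (4.8). For the first, put $\Gamma(t)=F_r(t,t_d)_{\mathbf e}$. By (2.3) and (4.8),
$$
|F_r(t,t')|\lesssim z'^{\,3\delta}\,\Gamma(t)/\Gamma(t')\qquad(t_d\le t'\le t).\tag{$*$}
$$

**The case $n\le m+1$.** Let $\bar\zeta$ solve $\dot{\bar\zeta}=(A_r+E-\beta/2)\bar\zeta$ with $\bar\zeta(0)=\mathbf e$. Then $\Sigma_j$ is its initial scalar amplitude times $\bar\zeta\otimes\bar\zeta$. Since $\int z^{3\delta}\|E\|\,dt=o(1)$, the bound $(*)$ gives $\bar\zeta=\Gamma(\mathbf e+o(1))$. This proves (4.14).

**The case $n\ge m+2$.** By symmetry, consider only the part of the shell in the positive octant. Let $\varepsilon$ now denote that part of the initial amplitude, composed with $X(0,\cdot)$. Extend $\nu$ from this part to all of $\Omega$ as the unit normal with initial value $k$.

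Let $\bar\zeta$ solve the same equation as above, with $\bar\zeta(0)=\zeta_{\rm in}$. It obeys the first bound in (4.13), by the same proof. The solution of (4.2) is
$$
\tau=\mathbb E(\bar\xi+w)^{\otimes2}+\varepsilon\cos\theta\,(\bar\zeta+\hat w)^{\otimes2},
$$
where $w$ and $\hat w$ vanish initially and solve the linear system
$$
\begin{aligned}
\dot w&=(\nabla v-\beta/2)w+(\bar\xi\cdot\nu)b,\qquad\dot{\hat w}=(\nabla v-\beta/2)\hat w+(\bar\zeta\cdot\nu)b,\\
b&=-\mathbb E[(\bar\xi\cdot\nu)w]-\varepsilon(\bar\zeta\cdot\nu)\big[\cos\theta\,(I-\nu\otimes\nu)\bar\zeta+\hat w\cos\theta-\langle\hat w\cos\theta\rangle\big].
\end{aligned}\tag{4.15}
$$
Indeed, $b$, $w$ and $\hat w$ are orthogonal to $\nu$ and have zero mean in $\theta$, so substitution gives (4.2). Thus
$$
\Sigma_j=\langle\mathbb E\,w\otimes w\rangle+\varepsilon\big\langle\cos\theta\,(\bar\zeta\otimes\hat w+\hat w\otimes\bar\zeta+\hat w\otimes\hat w)\big\rangle .\tag{4.16}
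$$

*Times $t\le t_d$.* By (K1), (4.7) and (4.10),
$$
\|\nabla v(t,X)-A_0\|\preceq K^{-16}\chi h .
$$
Hence $\|\bar\xi-\xi^0\|+\|\bar\zeta-\zeta^0\|\preceq K^{-16}\chi h^{1/2}$.

The normal is the direction of a covector solving $\dot k=-\nabla v^Tk$. By Duhamel's formula and (4.4), the relative error of this covector is
$$
\preceq\int_0^t(h/h')^{3/2}K^{-16}\chi(t')h'\,dt'\preceq K^{-1}(s_c/s)^{3/2}\le K^{-1/2}\chi(t).
$$
So $\|\nu-\nu^0\|\preceq K^{-1/2}\chi$.

The terms of (4.15) that couple $(w,\hat w)$ through $b$ have coefficients $\lesssim h^{1-\sigma}$, whose time integral is bounded. Subtract $\varepsilon\cos\theta$ times (4.6) from the equation for $w$. The resulting source is $\preceq\varepsilon_jK^{-1/2}\chi h^{3/2}+\varepsilon_jh\|\hat w\|$. Gronwall's inequality and (2.3) give
$$
\|w\|+\|\hat w\|\preceq\varepsilon_j\chi h^{1/2},\qquad
\|w-\varepsilon\cos\theta\,w^0\|\preceq\varepsilon_jK^{-1/2}\chi h^{1/2}.\tag{4.17}
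$$
By (4.9) and (4.16), $\|\Sigma_j\|\preceq\chi hH^{-18\sigma}$. Since $z\le2H$ and $H^{-\sigma}\le K^{-1}$, this proves (4.14) for $t_0<t_d$.

*Times $t\ge t_d$.* Now we need only a bound on $\nu$. By (K3) with $i=1$ and Morrey's inequality, $\nabla v(t,X)$ has $C^{1/2}$ norm at most $(H^+)^C$ at scale $r$. The covector equation gives the same bound for $\nu$. Interpolating with $|\nu|=1$ yields $\|\nu\|\lesssim(H^+)^{C\delta}$.

The coupling coefficients in (4.15) are therefore $\lesssim(H^+)^{C\delta}h^{1-\sigma}$. Because $\delta\ll\mu^{-4}$,
$$
\int_{t_d}^{t_0}z^{3\delta}\big(\|E\|+(H^+)^{C\delta}h^{1-\sigma}\big)dt\lesssim C_0\kappa+(H^+)^{C\delta}H_{n-1}^{-\sigma}=o(1).\tag{4.18}
$$
From $(*)$, (4.5), (4.17) and Lemma 4.2 we first get
$$
\|\bar\zeta\|\preceq K^{-1/2}W\Gamma,\qquad\|w\|+\|\hat w\|\preceq\varepsilon_jW\Gamma .
$$
So in the equation for $w$, the terms containing $\varepsilon$ form a source $\preceq K^{-1/2}\varepsilon_jW\Gamma h^{1-\sigma}$. At time $t_d$,
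$$
\|w-\varepsilon\cos\theta\,\varpi(t_d)\mathbf e\|\preceq K^{-1/2}\varepsilon_jW .
$$
A second application of $(*)$ and (4.18) gives
$$
\|w-\Gamma\,\varepsilon\cos\theta\,\varpi(t_d)\mathbf e\|\le o(1)\,z_0^{C\delta}\,\varepsilon_jW\Gamma .
$$
By the choice of $\varepsilon_j$, we have $\frac12(\varepsilon_jW\Gamma)^2=d_jD_j(t)_{\mathbf e}^{-2}$. The second term of (4.16) is $\preceq K^{-1/2}(\varepsilon_jW\Gamma)^2$. This proves (4.14).

In both time ranges, the same bounds show that on the $j$-th shell
$$
|\tau-\langle\tau\rangle|\le o(1)\,Hz^{-1-\sigma}.\tag{4.19}
$$
Indeed, the left side is $\lesssim\|w\|\|\bar\xi\|+\|w\|^2+\varepsilon_j(\|\bar\zeta\|+\|\hat w\|)^2$. In particular $|\tau|\le h_{H^+}$ everywhere.

### 4.5. Closing the estimates

**(K3).** Put $h=h_{H^+}$ and $y=h^{-1}\|\tau-S_0\|_{(i)}+\|\nu\|_{(i)}$. We have
$$
|\nabla v|+|\tau|+|S_0|\le Ch,\qquad |v|\le Ch|x|,\qquad|\nu|\le1.
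$$
The usual Moser product and commutator estimates for (4.2) give
$$
\dot y\le Chy+C\|\nabla U\|_{(i)} .
$$
Initially $y\le(H^+)^C$ for $i=1$, and $y\le(H^+)^{C/\kappa}$ for $i=2$. Since $\dot h\ge h^2/2$,
$$
\|\nabla\widehat U\|_{(i)}\le Chy\le Ch^Cy(0)+\frac{C}{C_1-C}\,Q_ih^{C_1}.
$$
None of these constants $C$ depends on $C_1$. So (K3) holds for $\widehat U$ when $C_1$ is large.

**(K1).** A given dyadic annulus meets $\lesssim1+\log z$ shells. Their radii $r_j$ differ from its radius by factors $\lesssim z^C$. The spare factor $z^{-\sigma}$ in (4.14) absorbs the resulting losses.

Put $\Sigma^*=\mathbf 1_{\{t\ge t_d\}}\sum_j\Sigma_j^*$. Together with (4.13), we get
$$
[\Sigma^*]_r+\sup_{|x|=r}|\Sigma^*|\lesssim\omega,\qquad[\langle\tau\rangle-S_0-\Sigma^*]_r\le o(1)\,\omega .\tag{4.20}
$$
The first constant does not depend on $C_0$. So Lemma 3.1 gives (K1) for $\widehat U$, once $C_0$ is large.

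**(K2).** For $t\ge t_d$, Lemma 3.1 and (4.20) give
$$
\Big|\nabla\widehat U(t,re_1)-\sum_{r_j\ge r}d_j\,\mathcal A_{\varphi_j}(\log D_j)\Big|\lesssim\omega(r,t)+o(1)\int_r^\infty\omega\,\frac{dr}r .
$$
Shells that are not entirely on the expected side of $\{|x|=r\}$ contribute $\lesssim\omega$, by the preceding count.

By (K2), $|\log D_j-\ell^*(H(r_j),t)|\le\delta\Psi\log z+\eta$. By (2.2), $\ell^*_{\mathbf e}\ge a\log z-1$ for $t\ge t_d$; when $n\ge m+2$ this uses $s_dH_{n-1}\exp\Lambda=o(1)$. So Lemma 3.2 applies.

Replacing the sum by an integral costs a relative error $\lesssim\kappa$ in each term. Using (3.1) and (4.7), with $H=H(r)$, we obtain
$$
\big|\nabla\widehat U(t,re_1)-A^*(H,t)+A^*(H^-,t)\big|
\le\tfrac14\big(\mathfrak t(H,t)-\mathfrak t(H^-,t)\big)+o(1)Hz^{-p}.\tag{4.21}
$$
For $t<t_d$ the same inequality holds, since then $\Sigma^*=0$ and $z^{-2}=o(1)z^{-p}$. Adding (4.1) proves (K2).

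**The fixed point.** By (4.2) and the weighted bounds, $\partial_t\nabla\widehat U$ is bounded in $L^2$. So the image of $\mathcal K$ is relatively compact in $C([0,1];L^2)$. Within $\mathcal K$, convergence in that space implies convergence of $\nabla U$ in $C([0,1];C^5)$. Hence the map is continuous, and Schauder's theorem gives a fixed point.

Property (c) was proved with (K3). Property (b) follows from (K1), (4.7), (4.19) and (4.20).

For (a), let $r\to0$ in (4.21). Since $H^+\ge2H^-$, (3.1) gives $\mathfrak t(H^+,t)-\mathfrak t(H^-,t)\gtrsim H^+z^{-p}$, which absorbs the last term. Proposition 4.1 is proved. ∎

## 5. Exact solutions

From now on, constants may also depend on $C_0$ and $\kappa$, but not on $C_2$, $m$ or $n$.

Smooth solutions of (2.1) exist locally, and continue while a high Sobolev norm stays bounded [2, 10]. Suppose $|\nabla u|+|\tau|\lesssim h=h_H$. Then the standard energy and Moser estimates give, for each $k$,
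$$
\frac d{dt}\mathcal E_k\lesssim_k h\,\mathcal E_k,\qquad\mathcal E_k=\varrho h\|u\|_{H^k}^2+\|\tau-gI\|_{H^k}^2 .\tag{5.1}
$$
For $\varrho=1$, the coupling term $h\|\nabla u\|_{H^k}\|\tau-gI\|_{H^k}$ is absorbed by the dissipation $h\|\nabla u\|_{H^k}^2$. For $\varrho=0$, use $\nabla u=\mathcal T(\tau-gI)$.

Put $N_n=H_{n+1}^{C_2}$. We construct smooth symmetric solutions $(u_n,\tau_n)$ of (2.1) on $[0,1]$, for $n\ge m$, with the following properties.

* **(I1)** $\tau_n(0,0)=S_{\rm in}$, and $A_0=\nabla u_n(\cdot,0)$ satisfies (4.1) for generation $n$, with $\eta=\eta_n$.
* **(I2)** $|\nabla u_n|+|\tau_n|\le C_*\int_0^{H^-}z^{-1-\sigma}dH+\eta_n$, and $\varrho|u_n|\le\eta_n$.
* **(I3)** The $W^{1,\infty}_{t,x}$ norms of $u_n,\nabla u_n,\tau_n$, and the $H^5$ norms of $\varrho u_n$ and $\tau_n-gI$, are at most $N_n^{1/10}$.

Here $C_*$ is a fixed multiple of the constant in Proposition 4.1(b), and $\eta_{n+1}=\eta_n+CN_n^{-1/4}$.

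For $n=m$, take $\varrho u(0)=0$ and $\tau(0)=gI+\psi(x)(S_{\rm in}-gI)$. Here $0\le\psi\le1$ is a radial cutoff equal to $1$ on $B_1$. These data are small, so the solution exists on $[0,1]$ and satisfies (I1)–(I3) with $\eta_m=o(1)$. Hence $\sup_n\eta_n=o(1)$.

Given $(u_n,\tau_n)$, apply Proposition 4.1. Note that $S_0=\tau_n(\cdot,0)$. Write $N=N_n$, $h=h_{H^+}$ and $q=10^4$. Let $Q$ denote any power of $H^+$ whose exponent is independent of $C_2,m,n$. For large $C_2$, each $Q$ below is at most $N^{1/100}$.

### 5.1. An approximate solution

Let $\phi$ be $\phi_0$ transported by $v$. On the set where $\tau$ depends on $\theta$, we have $\nabla\phi=|\nabla\phi|\nu$ and $Q^{-1}\le|\nabla\phi|\le Q$. Define
$$
U^{\rm osc}=-N^{-2}\operatorname{curl}\Big[\frac{\nabla\phi\times\partial_\theta^{-2}b}{|\nabla\phi|^3}\Big|_{\theta=N\phi}\Big],
$$
using mean-zero antiderivatives. For $n\le m+1$ there is no oscillation, and $U^{\rm osc}=0$. Since $b\perp\nu$,
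$$
\nabla U^{\rm osc}=b\otimes\nu+O(Q/N),\qquad|U^{\rm osc}|+N|U^{\rm osc}\cdot\nabla\phi|\le Q/N .
$$
So $v+U^{\rm osc}$ and $\tau|_{\theta=N\phi}$ solve the stress equation up to an error $O(Q/N)$, supported in a ball of radius $Q$.

Put $\pi=\nu\cdot(\tau-\langle\tau\rangle)\nu$. The matrix
$$
\mathcal Q=b\otimes\nu-\pi I+\tau-\langle\tau\rangle
$$
satisfies $\langle\mathcal Q\rangle=0$ and $\mathcal Q\nabla\phi=0$. Therefore $\operatorname{div}(\mathcal Q|_{\theta=N\phi})=(\operatorname{div}_x\mathcal Q)|_{\theta=N\phi}$.

One integration in $\theta$ writes this as $\operatorname{div}O(Q/N)+O(Q/N)$, with the same support. Apply $\nabla\Delta^{-1}$ to the last term. With (4.3), this shows that the Stokes equation holds up to the divergence of a field of $L^q$ norm at most $Q/N$.

Now shrink and superpose:
$$
u^\sharp(x)=N^{-8}(U+U^{\rm osc})(N^8x),\qquad\tau^\sharp(x)=(\tau|_{\theta=N\phi}-S_0)(N^8x),
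$$
$$
\tilde u=u_n+u^\sharp,\qquad\tilde\tau=\tau_n+\tau^\sharp .
$$
The additional error in the stress equation is
$$
(u_n-A_0x)\cdot\nabla\tau^\sharp+u^\sharp\cdot\nabla\tau_n-2\operatorname{Sym}\big[(\nabla u_n-A_0)\tau^\sharp+\nabla u^\sharp(\tau_n-S_0)\big].
$$
By (I3),
$$
|u_n-A_0x|\lesssim N^{1/10}|x|^{5/4},\qquad|\nabla u_n-A_0|+|\tau_n-S_0|\lesssim N^{1/10}|x| .
$$
By Proposition 4.1(c), the $L^q$ norms of
$$
|x|^{5/4}\nabla\tau^\sharp,\quad|x|\tau^\sharp,\quad|x|\nabla u^\sharp,\quad u^\sharp,\quad\partial_tu^\sharp
$$
are at most $Q/N$. These bounds also control the additional inertial term $\partial_tu^\sharp+u_n\cdot\nabla u^\sharp+u^\sharp\cdot\nabla\tilde u$.

Thus $(\tilde u,\tilde\tau)$ solves (2.1) with momentum residual $\operatorname{div}R_1+\varrho R_2$ and stress residual $R_3$, where
$$
\sup_t\|R_i\|_{L^q}\le\epsilon:=N^{-4/5}.\tag{5.2}
$$
By (I2) and Proposition 4.1(b), $|\nabla\tilde u|+|\tilde\tau|\lesssim h$ and $\varrho|\tilde u|\le1$.

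### 5.2. Correction to an exact solution

Let $(u,\tau)$ now be the exact solution with the initial data of $(\tilde u,\tilde\tau)$. If $\varrho=0$, only the stress is prescribed.

Let $\Phi$ be the flow of $u$ composed with the inverse flow of $\tilde u$. It preserves volume and fixes the origin. Put
$$
V=u\circ\Phi-\tilde u,\quad Y=\nabla\Phi-I,\quad Y_1=\nabla u\circ\Phi-\nabla\tilde u,\quad Y_2=\tau\circ\Phi-\tilde\tau .
$$
We work on an interval on which
$$
|Y|+|Y_1|+|Y_2|+\varrho|V|\le N^{-1/4}.\tag{5.3}
$$
The initial $H^5$ norms are at most $QN^{45}$. So (5.1) bounds the $H^5$ norms by $N^{46}$. The equations then bound the other norms in (I3) by $N^{100}$, and the space-time Lipschitz constants of $Y,Y_1,Y_2,V$ by $N^{200}$.

Put $\tilde D=\partial_t+\tilde u\cdot\nabla$. Then
$$
\begin{gathered}
\tilde DY=Y_1+(\nabla u\circ\Phi)Y-Y\nabla\tilde u,\qquad\nabla V=Y_1+(\nabla u\circ\Phi)Y,\\
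|\tilde DY_2|\lesssim h(|Y_1|+|Y_2|)+|R_3| .
\end{gathered}
$$
So $Z=\|Y\|_q+h^{-1}\|Y_2\|_q$ satisfies
$$
\dot Z\lesssim hZ+\|\nabla V\|_q+\epsilon,\qquad\|\operatorname{div}V\|_q\lesssim hZ .\tag{5.4}
$$

Piola's identity gives
$$
\varrho\tilde D(u\circ\Phi)=\operatorname{div}\big[\big((\nabla u+\tau-PI)\circ\Phi\big)\operatorname{cof}\nabla\Phi\big].
$$
For the pressure we use the div–curl theorem of [3]: the scalar product of a divergence-free $L^q$ field and an $L^{q'}$ gradient lies in the Hardy space $\mathcal H^1$, with the natural bound.

The rows of $\operatorname{cof}\nabla\Phi-I$ are divergence-free. Also
$$
\|P\circ\Phi\|_{BMO}\lesssim\|\tau\|_\infty+\varrho\|u\|_\infty^2\lesssim h.
$$
By duality, $\operatorname{div}[(P\circ\Phi)(\operatorname{cof}\nabla\Phi-I)]$ is the divergence of a field of $L^q$ norm $\lesssim h\|Y\|_q$. Subtracting the equation for $\tilde u$, we find
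$$
\varrho\tilde DV-\Delta V+\nabla P_1=\operatorname{div}R_4-\varrho R_2,\qquad\|R_4\|_q\lesssim hZ+\epsilon .
$$
It follows that, for every $t$,
$$
\int_0^t\big(\|\nabla V\|_q^q+\varrho\|V\|_q^q\big)\lesssim\int_0^t(hZ+\epsilon)^q .\tag{5.5}
$$

For $\varrho=0$ this is the Stokes estimate, which holds at each time.

For $\varrho=1$, split $V$ by the Leray projection. The gradient part has $L^q$ norm $\lesssim\|Y\|_q$, because $\operatorname{div}V=\operatorname{div}[(I-(\nabla\Phi)^{-1})\,u\circ\Phi]$. Its gradient is controlled by (5.4). The solenoidal part solves a heat equation with zero data, to which maximal $L^q$ regularity applies. The extra source $\operatorname{div}(V\otimes\tilde u)$ is handled by $|\tilde u|\le1$, the $t^{-1/2}$ gradient bound for the heat semigroup, and Gronwall's inequality.

Since (5.5) holds for every $t$, it remains true with the nonincreasing weight $h^{1-q}$ in both integrals. By (5.4) and Young's inequality,
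$$
\tfrac d{dt}Z^q\lesssim hZ^q+h^{1-q}\|\nabla V\|_q^q+\epsilon^q .
$$
Hence $Z(t)^q\lesssim\int_0^thZ^q+\epsilon^q$. Because $\int_0^1h\,dt\lesssim\log H^+$, we obtain $Z\le Q\epsilon$.

All quantities in (5.3) thus have space-time $L^q$ norm at most $N^{-1/2}$. Interpolating with their Lipschitz bounds gives the uniform bound
$$
CN^{-q/(2q+8)}N^{800/(q+4)}\le N^{-1/3}.
$$
For $\varrho=1$, extend them by zero to negative times before interpolating. For $\varrho=0$, interpolate at each time; this also verifies (5.3) at $t=0$.

This improves (5.3). So the solution exists on $[0,1]$ and satisfies (5.3) there. Call it $(u_{n+1},\tau_{n+1})$.

Properties (I1) and (I2) follow from (5.3) and Proposition 4.1(a), (b), (d). Property (I3) holds because $N_n^{100}\le N_{n+1}^{1/10}$. The induction is complete.

## 6. Proof of the theorem

**The data.** For $n\ge m+2$, the increments $\tau^\sharp(0)$ and $u^\sharp(0)$ are supported in $\{|x|\le QN^{-8}\}$, since $U$ vanishes at $t=0$. At $t=0$ they satisfy
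$$
|\tau^\sharp|+|\nabla u^\sharp|\lesssim H_n^{-8\sigma},\qquad|\nabla\tau^\sharp|+|\nabla^2u^\sharp|\le N^{10},\qquad\|(u^\sharp,\tau^\sharp)\|_{H^1}\le QN^{-3}.
$$
Take $\alpha=\sigma/(10\mu C_2)$. By interpolation, the $C^\alpha$ norms of $\tau^\sharp(0)$ and $\nabla u^\sharp(0)$ are $\lesssim H_n^{-6\sigma}$. So the data converge in the spaces of part 1, and the limit is smooth outside the origin.

The first two stress increments are positive semidefinite. Each later one is supported in $B_1$ and is bounded below by $-H_n^{-8\sigma}(S_{\rm in}-gI)$. Hence $\tau(0)\ge gI$, that is, $\mathsf C_0\ge I$.

**The solution.** By (I2), $|\nabla u_n|+|\tau_n|\lesssim1/s$ and $\varrho|u_n|\le1$, uniformly in $n$. The Schauder estimate for the steady or unsteady Stokes system, and the transport estimate, give
$$
[\nabla u_n(t)]_{C^\alpha}\lesssim\frac1s+\sup_{t'\le t}[\tau_n(t')]_{C^\alpha},\qquad
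[\tau_n(t)]_{C^\alpha}\lesssim1+\int_0^t\frac{[\tau_n]_{C^\alpha}+[\nabla u_n]_{C^\alpha}}{1-t'}\,dt' .
$$
By Gronwall's inequality, these seminorms are bounded by a fixed power of $2/s$. So is $\mathcal E_1$, by (5.1).

The equations give equicontinuity in time. A subsequence of $(u_n,\nabla u_n,\tau_n)$ therefore converges locally uniformly on $[0,1)\times\mathbb R^3$ to a solution with the regularity in part 2. Positive definiteness propagates along its Lipschitz flow.

For uniqueness, apply (5.4)–(5.5) with $\epsilon=0$ to two solutions in this class, on successive short intervals where $|Y|\le1/2$. Those estimates use no higher derivatives.

**Blow-up.** Passing to the limit in (I1) gives
$$
\Big|\,s\,\nabla u(t,0)-\int_0^\infty\frac{M(\log(y/s))}{(1+y)^2}\,dy\Big|\le\delta+o(1).
$$
The point $\log(1/s)$ lies in one of the intervals in (2.2), at distance at least $L_m$ from its ends. So some diagonal entry of the integral is at least $a-o(1)$. Hence $|\nabla u(t,0)|\ge1/(3s)$.

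Finally, each Littlewood–Paley block of $\nabla u(t)$ is bounded by a constant times $1+\sup_{t'\le t}\|\tau(t')\|_\infty$. By the polynomial $L^2$ and $C^\alpha$ bounds, all but $O(\log(2/s))$ of the blocks contribute $O(1)$ in total. Thus
$$
\frac1{3s}\le\|\nabla u(t)\|_\infty\lesssim\Big(1+\sup_{t'\le t}\|\tau(t')\|_\infty\Big)\log\frac2s .
$$
Undoing the rescaling completes the proof. ∎
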